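\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\nh}{\nabla_H}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathbb A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Critical order of vertical diffusivity]{The critical order of vertical diffusivity for the 3D primitive equations with horizontal viscosity}
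\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D primitive equations with only horizontal viscosity and with the vertical diffusivity $(-\partial_z^2)^{\alpha/2}$, driven by smooth forces. Cao, Li and Titi proved global well-posedness of the unforced system for $\alpha=2$. We show that the threshold for global regularity is $\alpha=1$. For every $\alpha\in(0,1)$, there are smooth solutions which blow up in finite time. Their forces are smooth through the blowup time and arbitrarily small, their velocity stays Lipschitz, and their temperature is bounded in $L^\infty$ but unbounded in every Sobolev space of positive order. For every $\alpha\in(1,2)$, strong solutions are global and unique, and smooth data give smooth solutions. The singularity comes from a temperature wave which reproduces itself infinitely often, each time at a higher frequency and in the perpendicular direction. The endpoint $\alpha=1$ is not settled.
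\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Large scale motions of the ocean and the atmosphere are commonly described by the primitive equations, in which the hydrostatic balance takes the place of the vertical momentum equation. This paper asks how much vertical heat diffusion is needed to keep their solutions regular. We consider the system
\begin{gather}
\partial_tv+(v\cdot\nh)v+w\partial_zv+\nh p-\Delta_Hv+f_0v^\perp=F,\label{1.1}\\
\partial_zp+T=0,\qquad \nh\cdot v+\partial_zw=0,\label{1.2}\\
\partial_tT+v\cdot\nh T+w\partial_zT+\Lambda^\alpha T=Q,\label{1.3}
\end{gather}
for the horizontal velocity $v=(v^1,v^2)$, the vertical velocity $w$, the pressure $p$ and the temperature $T$. Here $\nh=(\partial_x,\partial_y)$, $\Delta_H=\partial_x^2+\partial_y^2$, $v^\perp=(-v^2,v^1)$, $f_0\in\mathbb R$ is the Coriolis parameter, $F$ is a body force, $Q$ is a heat source, and
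\[
\Lambda^\alpha=(-\partial_z^2)^{\alpha/2},\qquad 0<\alpha<2 .
\]

The mathematical theory of the primitive equations goes back to Lions--Temam--Wang \cite{LTW}. With full viscosity and diffusivity, global well-posedness in three dimensions is due to Cao--Titi \cite{CT07}. Without viscosity, singularities can form, see Cao--Ibrahim--Nakanishi--Titi \cite{CINT} and Wong \cite{Wong}.

Several systems with partial dissipation are also globally well-posed. Full viscosity with vertical diffusivity was treated in \cite{CT12,CLT14}, and horizontal viscosity with horizontal diffusivity in \cite{CLT16}. The work closest to the present one is Cao--Li--Titi \cite{CLT}. It gives global well-posedness of (\ref{1.1})--(\ref{1.3}) for $\alpha=2$ and $F=Q=0$, provided $v_0\in H^2$, $T_0\in H^1\cap L^\infty$, and $\nh T_0\in L^q$ for some $q>2$. Cao--Li--Titi--Wang \cite{CLTW} weakened the assumption on $v_0$. All these papers use a diffusivity of second order. Fractional horizontal viscosity has been studied for the two-dimensional system without temperature, see Abdo--Lin--Tan \cite{ALT} and Lin--Tan \cite{LT}.

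As in \cite{CLT}, the domain is $\Omega=M\times(-h,h)$, with $M=(0,1)^2$, and we require that
\begin{gather}
v,w,p,T\text{ are periodic},\quad v,p\text{ are even in }z,\quad w,T\text{ are odd in }z,\label{BC}\\
(v,T)|_{t=0}=(v_0,T_0).\label{IC}
\end{gather}
A periodic pair $(v_0,T_0)$ is \emph{admissible} if $v_0$ is even in $z$, $T_0$ is odd in $z$, and $\int_{-h}^h\nh\cdot v_0\,dz=0$. The forces $(F,Q)$ are \emph{admissible} if they are periodic, of class $C^\infty$ on $\mathbb R^3\times[0,\infty)$, and respectively even and odd in $z$.

Let $\partial_z^{-1}$ denote the primitive with zero vertical mean, and set
\begin{gather*}
\Phi=\partial_z^{-1}T,\qquad w=-\partial_z^{-1}\nh\cdot v,\qquad S=(v\cdot\nh)v+w\partial_zv+f_0v^\perp,\\
\mathbb Pf=f-\nh\Delta_H^{-1}\nh\cdot\frac1{2h}\int_{-h}^hf\,dz .
\end{gather*}
Eliminating the pressure, one obtains the equivalent system
\begin{gather}
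\partial_tv-\Delta_Hv=\nh\Phi+\mathbb P(F-S),\label{M1}\\
\partial_tT+v\cdot\nh T+w\partial_zT+\Lambda^\alpha T=Q.\label{M2}
\end{gather}
We write $\|\cdot\|_p$ and $\|\cdot\|_{p,M}$ for the norms of $L^p(\Omega)$ and $L^p(M)$, and $L^a_zL^b_H$ for $L^a(-h,h;L^b(M))$. The operator $\mathbb P$ is bounded on this space when $1<b<\infty$. Integrals with no indicated domain are over $\Omega$.

\begin{definition}\label{def1}
Let $q\in(2,\infty)$. A pair $(v,T)$, admissible at each time, is a global strong solution if it satisfies (\ref{M1})--(\ref{M2}) a.e., takes the data (\ref{IC}), and, for all $\cT<\infty$,
\begin{gather*}
(v,T)\in L^\infty(0,\cT;H^1)\cap C([0,\cT];L^2),\qquad T\in L^\infty(0,\cT;L^\infty),\\
(\partial_zv,\nh T)\in L^\infty(0,\cT;L^q),\qquad \nh v\in L^2(0,\cT;H^1),\\
(\Lambda^{\alpha/2}\partial_zT,\partial_tv,\partial_tT)\in L^2(0,\cT;L^2).
\end{gather*}
\end{definition}

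Our results are the following two theorems. In both, $h>0$ and $f_0\in\mathbb R$ are arbitrary.

\begin{theorem}\label{thm1}
Let $1<\alpha<2$ and $\alpha':=\frac{\alpha}{\alpha-1}<q<\infty$. Assume that the data and the forces are admissible, and that, for some $\sigma>2/\alpha$,
\begin{equation}\label{data}
v_0\in W^{1,6}\cap L^2(-h,h;W^{\sigma,q}(M)),\quad T_0\in H^1\cap L^\infty,\quad(\partial_zv_0,\nh T_0)\in L^q .
\end{equation}
Then there is a unique global strong solution. On bounded sets of the class (\ref{data}), the solution map is Lipschitz from $L^2$ to $C([0,\cT];L^2)$. If the data are smooth, so is the solution.
\end{theorem}

\begin{theorem}\label{thm2}
Let $0<\alpha<1$, $k\in\mathbb N$ and $\delta>0$. There are a time $t_*\in(0,\delta)$, admissible forces with $\|(F,Q)\|_{C^k(\overline\Omega\times[0,\infty))}\le\delta$, and a smooth solution of (\ref{1.1})--(\ref{BC}) on $\overline\Omega\times[0,t_*)$, such that
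\[
\sup_{0\le t<t_*}\big(\|v\|_{W^{1,\infty}}+\|T\|_\infty\big)\le\delta,\qquad
\limsup_{t\uparrow t_*}\|T(t)\|_{H^\sigma}=\infty\quad\text{for every }\sigma>0 .
\]
No global strong solution has the same initial data and forces.
\end{theorem}

\begin{corollary}
Let $\alpha\in(0,2)$, $\alpha\neq1$. System (\ref{1.1})--(\ref{IC}) has a global smooth solution for all smooth admissible data and forces if and only if $\alpha>1$.
\end{corollary}

\begin{remark}
(i) Every $v_0\in H^3$ satisfies the conditions in (\ref{data}). If $\alpha>4/3$ and $q$ is close to $\alpha'$, so does every $v_0\in H^2$, because $H^2(M)\subset W^{1+2/q,q}(M)$. At $\alpha=2$, the condition $q>\alpha'$ becomes the condition $q>2$ of \cite{CLT}.

(ii) Adding vertical viscosity does not prevent the blowup, see Remark \ref{rem6}.

(iii) We do not decide the case $\alpha=1$. Also, the proof of Theorem \ref{thm2} uses both forces, and we make no claim about unforced blowup.
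\end{remark}

Let us explain the threshold. At high horizontal frequencies, (\ref{M1}) reduces to $-\Delta_Hv\approx\nh\Phi$, that is, $w\approx\partial_z^{-2}T$. The dangerous term in the equation for $\nh T$ is then $\nh w\,\partial_zT$. On a background of amplitude $a$ and vertical frequency $K$, it acts at the rate $aK$, while the diffusion acts at the rate $K^\alpha$.

For $\alpha=2$ this term is handled in \cite{CLT,CLTW} by moving $\partial_z$ onto $\nh T$, which is not possible for $\alpha<2$. We estimate $\int(A+T^2)|\partial T|^q$ instead, where $\partial=\partial_x,\partial_y$. This is an integral form of Bernstein's method, see \cite{CDV} for other nonlocal versions. Its dissipation controls the vertical increments of $T$ with the weight $|\partial T|^q$, so that the vertical derivative can be shared between two factors. For the velocity we use the $O(\sqrt p)$ growth of the $L^p$ norms from \cite{CLT16}, a variant of the decomposition of $v$ from \cite{CLT}, and horizontal maximal regularity as in \cite{CLTW}.

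For $\alpha<1$ we turn the same term into an instability. A very weak shear flow converts a temperature wave in the $x$ direction into rapid vertical oscillations. In the presence of a second weak shear, these amplify an exponentially small wave in the $y$ direction. A third shear then erases all dependence on $x$, by enhanced dissipation. What is left is a finer copy of the first wave, turned by a right angle. Blowup with smooth forces through successive amplification of finer and finer waves is an idea of C\'ordoba--Mart\'inez-Zoroa \cite{CMZ}, see also Alp\"oge--Buckmaster--Coiculescu \cite{ABC}. Blowup by self-replication appears in Tao \cite{Tao}. We control the instability in an analytic norm whose radius decreases at the linear growth rate, in the spirit of Han-Kwan--Nguyen \cite{HKN}.

Section \ref{sec2} contains the inequalities needed for $\alpha>1$. The a priori estimates are derived in Section \ref{sec3}, and Theorem \ref{thm1} is proved in Section \ref{sec4}. Section \ref{sec5}, which can be read independently, constructs one stage of the cascade. Theorem \ref{thm2} is proved in Section \ref{sec6}. The positive constants $C$ and $c$ may change from one occurrence to the next.

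\section{Preliminaries}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we assume that $1<\alpha<2$ and $\alpha'<r\le q<\infty$. In particular, $r>2$.

\begin{lemma}[see Lemma 2.2 in \cite{CLT16}]\label{log}
For periodic $f\in W^{1,4}(\Omega)$,
\[
\|f\|_\infty\le C\max\Big\{1,\sup_{p\ge2}\frac{\|f\|_p}{\sqrt p}\Big\}\log^{1/2}(e+\|f\|_{W^{1,4}}).
\]
\end{lemma}

\begin{lemma}\label{heat}
(i) For $1\le a\le b\le\infty$ and $0<t\le\cT$,
\[
\|\nh^je^{t\Delta_H}f\|_{b,M}\le Ct^{-\frac j2-\frac1a+\frac1b}\|f\|_{a,M}.
\]
(ii) For $1<a,b,p<\infty$, the map $f\mapsto\int_0^t\nh^2e^{(t-s)\Delta_H}f(s)\,ds$ is bounded on $L^p(0,\cT;L^a_zL^b_H)$.
\end{lemma}

\begin{proof}
Part (i) and maximal regularity in $L^b(0,\cT;L^b(M))$ are classical. Maximal regularity of an analytic semigroup does not depend on the time exponent in $(1,\infty)$, see \cite{Dore}. Change this exponent to $a$, integrate in $z$, and then change it to $p$.
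\end{proof}

Put $\delta_sf=f(x,y,z+s)-f(x,y,z)$. Parseval's identity gives
\begin{equation}\label{form}
\int f\Lambda^\alpha g=c_\alpha\int_{\mathbb R}\int\delta_sf\,\delta_sg\,\frac{ds}{|s|^{1+\alpha}},\qquad c_\alpha>0 .
\end{equation}
For a scalar function $g$ and $p\ge2$, set
\[
\gamma_s=|g(x,y,z)|+|g(x,y,z+s)|,\qquad
\cD_p[g]=\int_{\mathbb R}\int\gamma_s^{p-2}|\delta_sg|^2\frac{ds}{|s|^{1+\alpha}} .
\]
By (\ref{form}), $\int|g|^{p-2}g\Lambda^\alpha g\ge c\cD_p[g]$. In the next two lemmas all functions are smooth and periodic.

\begin{lemma}\label{stretch}
For $p\ge2$ and $\eta>0$,
\[
\int|f||g|^p\le\eta\cD_p[g]+C_\eta\big(1+\|f\|_{L^2_zL^\infty_H}^2\big)\|g\|_p^p .
\]
\end{lemma}

\begin{proof}
Let $G(z)=\||g|^{p/2}\|_{2,M}$. Then $|\delta_sG|^2\le C\int_M\gamma_s^{p-2}|\delta_sg|^2$. As $\alpha>1$, it follows that $\|G\|_{H^{1/2}}^2\le C(\|g\|_p^p+\cD_p[g])$. The left-hand side is at most
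\[
\|f\|_{L^2_zL^\infty_H}\|G\|_{L^4}^2\le C\|f\|_{L^2_zL^\infty_H}\|G\|_{L^2}\|G\|_{H^{1/2}},
\]
and the Young inequality finishes the proof.
\end{proof}

\begin{lemma}\label{key}
Let $\|T\|_\infty\le M_0$, $A=8M_0^2+1$, $\Psi(T,g)=(A+T^2)|g|^q$, and
\[
\cD=\cD_q[g]+\int_{\mathbb R}\int\gamma_s^q|\delta_sT|^2\frac{ds}{|s|^{1+\alpha}},\qquad
[W]=\|W\|_q+\|\partial_zW\|_{L^2_zL^q_H}.
\]
Then, for any $\eta>0$, and with constants depending on $M_0$,
\begin{gather}
\int(\Psi_T\Lambda^\alpha T+\Psi_g\Lambda^\alpha g)\ge c\cD,\label{key1}\\
\Big|\int W\partial_zT\,\Psi_g\Big|\le\eta\cD+C_\eta\big([W]^r\|g\|_q^{q-r}+\|g\|_q^q\big).\label{key2}
\end{gather}
\end{lemma}

\begin{proof}
For $|T|\le M_0$, the Hessian of $\Psi$ in the direction $(\xi_1,\xi_2)$ equals
\[
2|g|^q\xi_1^2+4qT|g|^{q-2}g\,\xi_1\xi_2+q(q-1)(A+T^2)|g|^{q-2}\xi_2^2\ \ge\ |g|^q\xi_1^2+|g|^{q-2}\xi_2^2 .
\]
Integrating along the segment from $(T,g)(z)$ to $(T,g)(z+s)$ and using (\ref{form}), we get (\ref{key1}).

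For (\ref{key2}) we use the dyadic argument behind Young's integral \cite{Young}. Put $B=AT+T^3/3$ and $f=W|g|^{q-2}g$, so that the integral is $q\int f\partial_zB$. The quantity $J(s)=s^{-1}\int f\delta_sB$ tends to $\int f\partial_zB$ as $s\to0$, and
\[
J(s)-J(2s)=-\frac1{2s}\int\delta_{-s}f\,\delta_sB .
\]
Sum over $s=2^{-j}s_0$, $j\ge1$, and average over $s_0\in(1,2)$ against $ds_0/s_0$. This gives
\[
\Big|\int f\partial_zB\Big|\le C\|f\|_1+C\int_0^1\!\int|\delta_{-s}f||\delta_sT|\frac{ds}{s^2}\le C\big([W]\|g\|_q^{q-1}+I_1+I_2\big),
\]
where
\[
I_1=\int_0^1\!\int|W(z-s)|\gamma_{-s}^{q-2}|\delta_{-s}g||\delta_sT|\frac{ds}{s^2},\qquad
I_2=\int_0^1\!\int|\delta_{-s}W||g|^{q-1}|\delta_sT|\frac{ds}{s^2}.
\]
Let $e(s)=\int\gamma_{-s}^q|\delta_sT|^2$. Since $\delta_sT(z)=\delta_{2s}T(z-s)-\delta_sT(z-s)$, we have
\[
\int_0^1e(s)s^{-1-\alpha}ds\le C\cD .
\]
By the H\"older inequality and $|\delta_sT|\le2M_0$,
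\[
\int|W(z-s)|^2\gamma_{-s}^{q-2}|\delta_sT|^2\le C\|W\|_q^2\|g\|_q^{\frac{2q}r-2}e(s)^{1-\frac2r}.
\]
Therefore
\[
I_1\le C\cD^{\frac12}[W]\|g\|_q^{\frac qr-1}\Big(\int_0^1\big(e(s)s^{-\alpha}\big)^{1-\frac2r}s^{2(\alpha-1-\frac\alpha r)}\frac{ds}s\Big)^{\frac12}
\le C[W]\|g\|_q^{\frac qr-1}\cD^{1-\frac1r},
\]
because $r>\alpha'$ means exactly that $\alpha-1-\alpha/r>0$. Finally, $\|\delta_{-s}W\|_q\le Cs^{1/2}[W]$, so that
\[
I_2\le C[W]\|g\|_q^{\frac q2-1}\int_0^1e(s)^{\frac12}s^{-\frac32}ds\le C[W]\|g\|_q^{\frac q2-1}\cD^{\frac12},
\]
where we used $\alpha>1$. The Young inequality yields (\ref{key2}).
\end{proof}

\begin{lemma}\label{prod}
If $f$ is periodic and $\|f\|_{H^1}+\|\nh f\|_q\le M_0$, then, for any $\eta>0$,
\[
\Big|\int W\partial_zf\,g\Big|\le\eta\big(\|W\|_2^2+\|\partial_zW\|_2^2+\|\Lambda^{\alpha/2}g\|_2^2\big)+C_{\eta,M_0}\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\vartheta=\frac q{2q-2}$. As $q>\alpha'$, we can pick $\beta\in(\vartheta,\alpha/2)$. The Gagliardo--Nirenberg inequality on $M$ gives, for $|s|\le1$,
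\[
\|\delta_sf\|_{L^2_zL^\infty_H}\le C\|\delta_sf\|_2^{1-\vartheta}\|\nh f\|_q^\vartheta+C\|\delta_sf\|_2\le C|s|^{1-\vartheta}.
\]
So $\partial_zf(x,y,\cdot)$ is bounded in $H^{-\beta}$, uniformly in $(x,y)$. In one dimension, $\|Wg\|_{H^\beta}\le C\|W\|_{H^1}\|g\|_{H^\beta}$. It remains to integrate over $M$ and to interpolate $H^\beta$ between $L^2$ and $H^{\alpha/2}$.
\end{proof}

\section{System with diffusivity of order greater than one}\label{sec3}

\begin{proposition}\label{local}
Smooth admissible data and forces have a smooth solution on a maximal interval $[0,t^*)$. If $t^*<\infty$, its $H^4$ norm is unbounded.
\end{proposition}

\begin{proof}
The field $(v,w)$ is divergence free, $\|w\|_{H^k}\le C\|\nh v\|_{H^k}$, and $\|\nabla w\|_\infty\le C\|v\|_{H^4}$. The usual commutator estimate therefore gives, for $k\ge4$,
\[
\frac d{dt}\|(v,T)\|_{H^k}^2+\|\nh v\|_{H^k}^2\le C_k\big(1+\|(v,T)\|_{H^4}^2\big)\big(1+\|(v,T)\|_{H^k}^2\big).
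\]
The same inequality holds for the Fourier--Galerkin approximations. They are thus bounded in every $H^k$ for a time determined by the $H^4$ norm of the data, and one passes to the limit.
\end{proof}

We now fix $\cT<\infty$ and estimate this solution for $t<\min\{t^*,\cT\}$. Time norms refer to this interval. We may assume that $\sigma<2$ in (\ref{data}), and we choose $r\in(\alpha',q]$ with $r(1-\sigma/2)<1$. Except in the last subsection, constants depend on the data only through the norms in (\ref{data}).

\subsection{A priori estimates on $v$}

\begin{proposition}\label{basic}
We have $\|T\|_\infty\le C$, $\|\nh v\|_{L^2_tL^2}\le C$, and $\|v\|_p\le C\sqrt p$ for all $p\ge2$.
\end{proposition}

\begin{proof}
The first bound is the maximum principle. The second one, together with $\|v\|_2\le C$, is the energy estimate. The third is due to \cite{CLT16} when $F=0$, and we include a proof.

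For $p\ge4$, let
\[
D=\int|v|^{p-2}\big(|\nh v|^2+(p-2)|\nh|v||^2\big),\qquad G=\Big(\int_{-h}^h|v|^pdz\Big)^{1/2}.
\]
Then $\|G\|_{2,M}^2=\|v\|_p^p$ and $\|\nh G\|_{2,M}^2\le pD$. Write $\nh\pi=(1-\mathbb P)(F-S)$ and $y=(1+\|v\|_p^p)^{1/p}$. Testing (\ref{M1}) with $|v|^{p-2}v$ gives
\[
y^{p-1}y'+\tfrac12D\le Cpy^{p-2}+Cy^{p-1}+C\int_M|\nh\pi|\,G^{2-2/p}.
\]
An integration by parts in $z$ shows that $\|\nh\pi\|_{b,M}\le C(1+\||v||\nh v|\|_b)$ for $1<b\le2$. If $p=4$, the last term is at most
\[
C\|\nh\pi\|_{4/3,M}\|G\|_{2,M}^{1/2}\|G\|_{H^1(M)}\le\tfrac14D+C(1+\|\nh v\|_2^2)y^4 .
\]
By the Gronwall inequality, $|v||\nh v|$ is bounded in $L^2_tL^2$. Hence $\ell=1+\|\nh\pi\|_{2,M}$ is bounded in $L^2_t$. For general $p$, the last term is at most
\[
C\ell\big(\|G\|_{2,M}\|G\|_{H^1(M)}\big)^{1-1/p}\le\tfrac14D+C\ell^2(y^p+py^{p-\mu}),\qquad\mu=\tfrac{2p}{p+1}.
\]
Thus $(y^\mu)'\le C\ell^2(y^\mu+p)$, and $y\le(Cp)^{1/\mu}\le C\sqrt p$.
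\end{proof}

Set $u=\partial_zv$, and split $v=v_T+\zeta$, where
\[
v_T=\int_0^te^{(t-s)\Delta_H}\nh\Phi\,ds,\qquad\zeta=e^{t\Delta_H}v_0+\int_0^te^{(t-s)\Delta_H}\mathbb P(F-S)\,ds .
\]

\begin{proposition}\label{propu}
We have $\|u\|_6+\|u\|_q\le C$ and $\|\nh u\|_{L^2_tL^2}+\|\nh\zeta\|_{L^2_tL^2_zL^\infty_H}\le C$.
\end{proposition}

\begin{proof}
The function $u$ satisfies
\[
\partial_tu+(v\cdot\nh)u+w\partial_zu-\Delta_Hu+f_0u^\perp=(\nh\cdot v)u-(u\cdot\nh)v+\nh T+\partial_zF .
\]
Test with $|u|^{p-2}u$, $p\ge2$, and move the horizontal derivatives off $v$ and $T$ on the right. This gives
\begin{equation}\label{up}
\frac d{dt}\|u\|_p^p+\int|u|^{p-2}|\nh u|^2\le C_p(1+\|v\|_\infty^2)(1+\|u\|_p^p).
\end{equation}
Let $I(t)=1+\int_0^t\|v\|_\infty^2ds$. On $(0,t)$, the norms of $u$ in $L^\infty_tL^6$ and of $\nh u$ in $L^2_tL^2$ are at most $e^{CI(t)}$. Since
\[
\|S\|_{L^6_zL^{3/2}_H}\le C(\|v\|_6+\|u\|_6)(1+\|\nh v\|_2+\|\nh u\|_2),
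\]
the same kind of bound holds for $S$ in $L^2_tL^6_zL^{3/2}_H$. Lemma \ref{heat}(i), with the integrable singularity $t^{-11/12}$, then bounds $\nh\zeta$ in $L^2_tL^4$. Lemma \ref{heat}(ii) bounds $\nh v_T$ in the same space. Hence
\[
\int_0^t\|v\|_{W^{1,4}}^2ds\le e^{CI(t)}.
\]
By Lemma \ref{log}, Proposition \ref{basic} and the Jensen inequality,
\[
I(t)-I(t_0)\le C(t-t_0)\log\Big(e+\frac{e^{CI(t)}}{t-t_0}\Big)\le C_0(t-t_0)I(t)+C,\qquad t_0<t .
\]
Iterating over intervals of length $1/(2C_0)$, we get $I\le C$. The bounds on $u$ follow from (\ref{up}).

Now $\nh v$ and $w$ are bounded in $L^2_tL^4$, so $S$ is bounded in $L^2_tL^{12/5}$. Lemma \ref{heat}(i), again with the singularity $t^{-11/12}$, and the inequality $\|\nh e^{t\Delta_H}v_0\|_{L^2_zL^\infty_H}\le Ct^{-1/6}\|\nh v_0\|_6$ give the bound on $\nh\zeta$.
\end{proof}

\begin{proposition}\label{propmax}
We have
\begin{gather}
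\|\nh v_T(t)\|_\infty\le C\log\Big(e+\sup_{s\le t}\|\nh T(s)\|_q\Big),\label{vT}\\
\int_0^t\|\nh^2v\|_{L^2_zL^q_H}^rds\le C+C\int_0^t\|\nh T\|_q^rds.\label{mr}
\end{gather}
\end{proposition}

\begin{proof}
By Lemma \ref{heat}(i), $\|\nh^2e^{s\Delta_H}\Phi\|_\infty\le C\min\{s^{-1},s^{-1/2-1/q}\|\nh T\|_q\}$. Integrating in $s$ gives (\ref{vT}). Next, for $a\in\{2,q\}$ and $\eta>0$,
\begin{equation}\label{Sq}
\|S\|_{L^a_zL^q_H}\le C(\|v\|_q+\|u\|_q)\big(1+\|\nh v\|_{L^a_zL^\infty_H}\big)\le\eta\|\nh^2v\|_{L^a_zL^q_H}+C_\eta,
\end{equation}
since $q>2$. Moreover, $\|\nh^2e^{t\Delta_H}v_0\|_{L^2_zL^q_H}\le Ct^{\sigma/2-1}$, which belongs to $L^r_t$. Lemma \ref{heat}(ii), with $\eta$ small, yields (\ref{mr}).
\end{proof}

\subsection{A priori estimates on $\nabla T$}

\begin{proposition}\label{propT}
All the norms in Definition \ref{def1} are bounded by $C$, and so is $\|\nh v\|_{L^2_tL^2_zL^\infty_H}$.
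\end{proposition}

\begin{proof}
Let $\mathcal L=\partial_t+v\cdot\nh+w\partial_z+\Lambda^\alpha$. For $\partial\in\{\partial_x,\partial_y\}$,
\[
\mathcal L\partial T=-\partial v\cdot\nh T-\partial w\,\partial_zT+\partial Q .
\]
Let $\mathcal E=1+\int(\Psi(T,\partial_xT)+\Psi(T,\partial_yT))$, which is comparable to $1+\|\nh T\|_q^q$. The transport terms do not contribute to $\mathcal E'$. We apply Lemma \ref{key} with $W=\partial w$, noting that $[W]\le C\|\nh^2v\|_{L^2_zL^q_H}$, and Lemma \ref{stretch} to the components of $\nh\zeta$. The result is
\[
\mathcal E'\le C\big(1+\|\nh\zeta\|_{L^2_zL^\infty_H}^2+\|\nh v_T\|_\infty\big)\mathcal E+C\|\nh^2v\|_{L^2_zL^q_H}^r\mathcal E^{1-r/q}.
\]
By Proposition \ref{propmax}, the function $y(t)=\sup_{s\le t}\mathcal E(s)^{r/q}$ satisfies
\[
y(t)\le C+C\int_0^t\big(1+\|\nh\zeta\|_{L^2_zL^\infty_H}^2\big)\,y\log(e+y)\,ds .
\]
Proposition \ref{propu} and the logarithmic Gronwall inequality give $\|\nh T\|_q\le C$. By (\ref{vT}) and (\ref{mr}), $\nh v$ is then bounded in $L^2_tL^2_zL^\infty_H$ and in $L^2_tH^1$.

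Next,
\begin{equation}\label{Tz}
\mathcal L\partial_zT=(\nh\cdot v)\partial_zT-u\cdot\nh T+\partial_zQ .
\end{equation}
We test with $\partial_zT$. Lemma \ref{stretch} handles the first term. As $\alpha>1$, we have $\|g\|_{L^\infty_zL^2_H}\le C(\|g\|_2+\|\Lambda^{\alpha/2}g\|_2)$, and so
\begin{equation}\label{tri}
\int|f||\nh T||g|\le C(\|f\|_2+\|\nh f\|_2)\|\nh T\|_q(\|g\|_2+\|\Lambda^{\alpha/2}g\|_2).
\end{equation}
With $f=u$, this handles the second term. Thus $\partial_zT$ is bounded in $L^\infty_tL^2$, and $\Lambda^{\alpha/2}\partial_zT$ in $L^2_tL^2$. Since $v$ and $w$ are bounded in $L^2_tL^\infty$, the equations bound the time derivatives.
\end{proof}

\subsection{A priori $L^\infty_t(H^4)$ estimate}

\begin{proposition}\label{H4}
The norm $\|(v,T)\|_{H^4}$ is bounded by a constant depending on $\cT$, the forces and the smooth data. Consequently, $t^*=\infty$.
\end{proposition}

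\begin{proof}
For smooth data the preceding estimates hold with every large $q$. By (\ref{Tz}) and Lemma \ref{stretch}, $\partial_zT$ is bounded in $L^\infty_tL^p$ for all $p<\infty$. By (\ref{Sq}) with $a=q$ and Lemma \ref{heat}(ii), $\nh^2v$ is bounded in $L^p_tL^p$. Hence $\nabla(v,w,T)$ is bounded in $L^p_tL^p$ for all $p<\infty$. Put
\[
\cX^2=1+\int\big(|v|^2+T^2\big)+\sum_{i=1}^3\int\big(|\partial_i^4v|^2+|\partial_i^4T|^2\big),\qquad\cY^2=\cX^2+\|\nh v\|_{H^4}^2+\|\Lambda^{\alpha/2}T\|_{H^4}^2 .
\]
We have $\|\nabla(v,w,T)\|_{H^3}\le C\cY$. Interpolating between $L^p$, with $p$ large, and $H^2$, we also have $\|\nabla(v,w,T)\|_\infty\le\ell(t)\cX^{1/72}$ with $\ell\in L^{144}_t$. Call $\nh v$, $\partial_zw$ and $\partial_zT$ \emph{good}. Their $H^3$ norms are at most $C\cY^{11/12}$, because $\|\nh v\|_{H^3}\le C\cY^{4/5}$, $\|T\|_{H^3}\le C\cX^{3/4}$, and $\|\partial_zT\|_{H^3}\le C\|T\|_{H^3}^{1/3}\|\Lambda^{3/2}T\|_{H^3}^{2/3}$.

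Write $\mathbf u=(v,w)$. The nonlinear terms in $\frac d{dt}\cX^2$ are multiples of
\[
\int\partial_i^j(\partial_i\mathbf u^l)\ \partial_i^{3-j}(\partial_lf)\cdot\partial_i^3(\partial_if),\qquad f\in\{v,T\},\quad0\le j\le3 .
\]
By the Gagliardo--Nirenberg inequality, each is at most
\[
C\ell\cX^{1/72}\|\partial_i\mathbf u^l\|_{H^3}^{j/3}\|\partial_lf\|_{H^3}^{1-j/3}\|\partial_if\|_{H^3}.
\]
If a good function occurs here with a positive exponent, this is at most $C\ell\cY^{2-1/72}\le\eta\cY^2+C_\eta\ell^{144}$. The only other terms are, with $\partial$ horizontal,
\[
\int(\partial v\cdot\nh\partial^3T)\partial^4T,\quad\int\partial^4w\,\partial_zT\,\partial^4T,\quad\int(\partial_z^4v\cdot\nh)v\cdot\partial_z^4v,\quad\int(\nh\cdot v)|\partial_z^4v|^2 .
\]
Lemma \ref{stretch} applies to the first, and Lemma \ref{prod} to the second. The last two are at most $C\|v\|_\infty\cX\cY$, after a horizontal integration by parts. The linear terms are at most $C\cX\cY$. Altogether,
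\[
\frac d{dt}\cX^2+c\cY^2\le C\big(1+\|v\|_\infty^2+\|\nh v\|_{L^2_zL^\infty_H}^2\big)\cX^2+C\ell^{144},
\]
and the Gronwall inequality applies.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Continuous dependence and uniqueness.} Let $(v,w,T)$ be the difference of two strong solutions $(v_i,w_i,T_i)$ with the same forces. Their regularity justifies the identity
\begin{multline}\label{diff}
\frac12\frac d{dt}\big(\|v\|_2^2+\|T\|_2^2\big)+\|\nh v\|_2^2+\|\Lambda^{\alpha/2}T\|_2^2=-\int\Phi\,\nh\cdot v\\
-\int\big((v\cdot\nh)v_2+w\partial_zv_2\big)\cdot v-\int(v\cdot\nh T_2+w\partial_zT_2)T .
\end{multline}
By the Ladyzhenskaya inequality on $M$, the second integral is at most
\begin{multline*}
C\|\nh v_2\|_{L^\infty_zL^2_H}\|v\|_{L^2_zL^4_H}^2+C\|\nh v\|_2\|\partial_zv_2\|_{L^2_zL^4_H}\|v\|_{L^2_zL^4_H}\\
\le\tfrac14\|\nh v\|_2^2+C\big(1+\|\nh v_2\|_{H^1}^2\big)\|v\|_2^2 .
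\end{multline*}
The term $\int w\partial_zT_2\,T$ is covered by Lemma \ref{prod}. For $\int v\cdot\nh T_2\,T$ we argue as in (\ref{tri}), using $\|T\|_{L^\infty_zL^2_H}\le\eta\|\Lambda^{\alpha/2}T\|_2+C_\eta\|T\|_2$. The Gronwall inequality gives
\begin{equation}\label{stab}
\sup_{t\le\cT}\|(v,T)\|_2^2+\int_0^\cT\|\nh v\|_2^2dt\le C\|(v,T)(0)\|_2^2,
\end{equation}
where $C$ depends only on $\cT$ and the norms of $(v_2,T_2)$ in Definition \ref{def1}. In particular, strong solutions are unique.

\textbf{Global existence.} Smooth data have global smooth solutions, by Proposition \ref{H4}. Given data as in (\ref{data}), we mollify them. This preserves admissibility and the bounds. The corresponding solutions are uniformly bounded by Proposition \ref{propT}, and by (\ref{stab}) their components $v$, $w$ and $T$ converge strongly in $L^2_tL^2$. The limit is a strong solution with the same bounds. The Lipschitz dependence follows from (\ref{stab}).
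\end{proof}

\section{System with diffusivity of order less than one}\label{sec5}

From now on $0<\alpha<1$, the integer $n$ is large, and constants depend only on $\alpha$, $h$ and $f_0$. Set
\begin{gather*}
K_n=\frac\pi h2^{n^2},\qquad N_n=2\pi\,2^{\lfloor n^{5/2}\rfloor},\qquad m_n=2\pi n^4+\frac\pi8,\\
\ep_n=e^{-n^{1/2}},\qquad\rho_n=e^{-n^{3/4}},\qquad a_n=\ep_n^{-2}K_n^{\alpha-1}.
\end{gather*}
We drop the index $n$, and write the index $+$ for $n+1$. For every fixed $C$,
\begin{equation}\label{orders}
\begin{gathered}
n^C\ll\ep^{-1},\qquad\ep^{-C}\ll\rho^{-1},\qquad\rho^{-C}\ll2^n,\\
2^n,\ K_+/K,\ N_+/N=K^{o(1)},\qquad K=N^{o(1)},\qquad N=e^{o(m)} .
\end{gathered}
\end{equation}
The hypothesis $\alpha<1$ enters through the inequality
\begin{equation}\label{kappa}
\kappa:=a_+K^{1-\alpha}=\ep_+^{-2}2^{-(1-\alpha)(2n+1)}\le\rho^4 .
\end{equation}

\subsection{One stage of the cascade}

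Let $\|f\|_\A$ be the sum of the moduli of the Fourier coefficients of $f$. Denote by $\bar f$ the average of $f$ over $M$, and by $\langle f\rangle$ its average in $x$. For $f$ odd in $z$, put
\[
\cV f=\nh(-\Delta_H)^{-1}\partial_z^{-1}(f-\bar f),\qquad\cW f=\partial_z^{-2}(f-\bar f).
\]
Then $-\Delta_H\cV T=\nh\Phi$, and the vertical velocity belonging to $\cV T$ is $\cW T$.

Choose smooth odd periodic functions $\phi_n(z)$ with $\|\phi_n\|_{C^2}\le n^C$. On $(0,h)$ we require that $0\le\phi_n\le1$, that $\phi_n=1$ for $|z-\frac h2|\le h(\frac18+\frac1{n+1})$, and that $\phi_n=0$ for $|z-\frac h2|\ge h(\frac18+\frac1n)$. The function $W_*=(-\partial_z^2)^{-1}\phi_+$ is concave and positive on $(0,h)$, and $W_*\ge c$ on $[h/4,3h/4]$. Hence $\omega=\phi_+/W_*$ is smooth, even and nonnegative, and
\begin{equation}\label{omega}
\|\omega\|_{C^2}\le n^C,\qquad\omega\phi^2=\omega,\qquad\int_{-h}^h\omega|W|^2dz\le\int_{-h}^h|W'|^2dz
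\end{equation}
for every smooth odd periodic $W$. Indeed, the two integrals differ by $2\int_0^hW_*^2|(W/W_*)'|^2dz$.

\begin{definition}\label{state}
An admissible pair $(v_0,T_0)$ is an $n$-state if it is a trigonometric polynomial in the modes $e^{i(jNx+kz)}$, with $j\in\mathbb Z$, $|j|\le m$, $|k|\le\ep K$, and if
\[
T_0=\bar T_0+a\Re\big(e^{iNx}\varphi(z)\big)+T^\sharp,
\]
where $T^\sharp$ contains the modes with $|j|\ge2$, and
\begin{gather*}
\|\varphi-\phi\|_\A\le\ep^{1/2},\qquad\|T^\sharp\|_\A\le\rho^2a,\qquad\|\partial_z\bar T_0\|_\A\le\rho^2K^\alpha,\\
\|\bar v_0\|_\A\le(KN)^{-1},\qquad\|v_0-\bar v_0-\cV T_0\|_\A\le N^{-2}.
\end{gather*}
\end{definition}

Write $X=Nx$, $Y=N_+y$ and $L=m^4$. All functions in this section have the form
\[
f=\sum f_{jlk}\,e^{i(jX+lY+kz)},\qquad j,l\in\mathbb Z,\quad k\in\tfrac\pi h\mathbb Z .
\]
Let $\Pi$ be the projection onto $|j|\le L$, $|l|\le m$, $|k|\le K/\ep$, and let $P$ be the projection onto $|k|\le K/10$. We consider the truncated system
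\begin{equation}\label{gal}
\begin{gathered}
\partial_tv-\Delta_Hv+\Pi\mathbb PS-\nh\Phi=F_n,\\
\partial_tT+\Pi(v\cdot\nh T+w\partial_zT)+\Lambda^\alpha T=Q_n,
\end{gathered}
\end{equation}
with forces in the range of $\Pi$ and $\mathbb PF_n=F_n$. It is a system of ordinary differential equations which preserves admissibility. Its solutions are global, by the energy estimate.

\begin{proposition}\label{stage}
Let $n$ be large and let $(v_0,T_0)$ be an $n$-state. There are $d_n\in[K^{-1},n^CK^{-\alpha}]$ and admissible forces $(F_n,Q_n)$, supported in $N^{-1}\le t\le d_n$, with $\|(F_n,Q_n)\|_{C^k}\le C_kN^{-1/2}$ for all $k$, for which the solution of (\ref{gal}) has the following properties on $[0,d_n+N^{-1}]$.

(i) $\|T\|_\A\le\|\bar T_0\|_\A+K^{(\alpha-1)/2}$ and $\|v\|_\A+\|\nabla v\|_\A\le K^{(\alpha-1)/2}$.

(ii) $\|(1-\Pi)\mathbb PS\|_\A+\|(1-\Pi)(v\cdot\nh T+w\partial_zT)\|_\A\le e^{-m/2}$.

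(iii) At $t=d_n$, we have $\|(v,T)-\langle(v,T)\rangle\|_\A\le e^{-m}$, and $\langle(v,T)\rangle$ is an $(n+1)$-state in the rotated coordinates $(y,-x)$.
\end{proposition}

The proof takes up the rest of this section. We use the time $\tau=K^\alpha t$ and the operator $D=K^{-1}\partial_z$. The four steps of the stage end at the times
\[
\tau_1=2^{-n},\qquad\tau_2=\tau_1+\sqrt2\,m\ep,\qquad\tau_3=\tau_2+n,\qquad\tau_4=\tau_3+m/\lambda,
\]
where $\lambda=c_0L^{-2}$, with $c_0$ fixed in Lemma \ref{shear}. We set $d_n=K^{-\alpha}\tau_4$, and work on $0\le\tau\le\tau_5:=\tau_4+2^{-n}$. Note that $\tau_5\le n^C$.

All estimates are made in the time-dependent norm
\begin{equation}\label{norm}
\|f\|=\sum|f_{jlk}|\exp\Big(\frac{m|j|}L+\frac{m\ep|k|}K\Big)R(\tau)^{|l|}\,\Gamma(\tau)^{\min\{|j|,1\}} .
\end{equation}
Here $\Gamma(\tau)=e^{\lambda\max\{\tau-\tau_3,0\}}$, and
\[
R(\tau)=\frac\rho\kappa\exp\Big(\frac{\tau_2-\tau}{\sqrt2\,\ep}\Big)\quad\text{on }[\tau_1,\tau_2],
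\]
with $R$ extended by its end values outside this interval. The factor $R$ compensates for the growth of the new wave, and $\Gamma$ for the decay of the old one. The weight is submultiplicative, and $R\ge e$ by (\ref{kappa}). Therefore
\begin{equation}\label{alg}
\|fg\|\le\|f\|\|g\|,\qquad\|f\|_\A\le\|f\|,\qquad\|(1-\Pi)f\|_\A\le e^{-m}\|f\| .
\end{equation}
For $\tau\le\tau_3$, the weight is at most $2$ on the modes with $l=0$, $|j|\le m$, $|k|\le3K$. The symbol $O(\cdot)$ will refer to the norm (\ref{norm}), unless another is named.

\subsection{Two linear systems}

The first lemma concerns shear flows in the $x$ direction.

\begin{lemma}\label{shear}
Let $\mathcal S=\Pi\cos(Kz)\partial_X$ act on the range of $\Pi$, and freeze $\tau$ in (\ref{norm}). Then $\|e^{-\sigma\mathcal S}\|\le C\ep^{-1/2}$ for $|\sigma|\le3$. If $c_0$ is small enough, then, on the modes with $j\ne0$,
\[
\|e^{-\sigma(|D|^\alpha+\mathcal S/L)}\|\le C\ep^{-1/2}e^{-\lambda\sigma},\qquad\sigma\ge0 .
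\]
\end{lemma}

\begin{proof}
Both operators preserve $j$, $l$ and the class of $k$ modulo $K$. Each such block has dimension at most $3/\ep$, so passing from $\ell^2$ to $\ell^1$ costs $C\ep^{-1/2}$. Conjugation by $e^{m\ep|k|/K}$ changes $\mathcal S$ by an operator of norm at most $CLm\ep\ll\lambda$ on $\ell^2$. By the Duhamel formula, it is thus enough to prove, in unweighted $\ell^2$, boundedness in the first case and the bound $Ce^{-2\lambda\sigma}$ in the second.

The first is clear, since $\mathcal S$ is skew-adjoint. For the second we use a hypocoercivity argument, see \cite{Villani}. Let $g$ be a solution in one block, and $\mu=j/L$, so that $L^{-1}\le|\mu|\le1$. At most one mode of the block has $|k|<K/2$. If there is none, the decay rate is at least $1/2$. Otherwise, let $g_0$ be its coefficient, $g_1$ the coefficient of $k+K$, and $g_H$ the vector of all coefficients except $g_0$. Then $\frac d{d\sigma}|g|^2\le-|g_H|^2$. Moreover,
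\[
|\dot g_0|\le|g_0|+C|g_H|,\qquad\big|\dot g_1+\tfrac{i\mu}2g_0\big|\le C|g_H| .
\]
Hence $\mathcal I=\mu\Re(ig_0\overline{g_1})$ satisfies
\[
\dot{\mathcal I}\le-\tfrac{\mu^2}2|g_0|^2+C|\mu||g_0||g_H|+C|g_H|^2\le-\tfrac{\mu^2}4|g_0|^2+C|g_H|^2 .
\]
For small $c$, the quantity $|g|^2+c\mathcal I$ is comparable to $|g|^2$ and decays at a rate which is at least a constant times $\mu^2$.
\end{proof}

The second lemma describes the instability. On $[\tau_1,\tau_2]$ we use the time $\sigma=(\tau-\tau_1)/\ep\in[0,\sigma_*]$, where $\sigma_*=\sqrt2\,m$. For functions $p,g$ in the range of $P\Pi$ which are odd in $z$, consider
\begin{equation}\label{pg}
\partial_\sigma p=-\partial_Yg,\qquad\partial_\sigma g=\mathcal Bp:=-P\Pi(\omega\cos X\,\cW p).
\end{equation}
On the modes with $l\ne0$ we have $\mathcal B=\mathcal C\otimes\mathcal K$. Here $\mathcal C$ is multiplication by $\cos X$ followed by truncation to $|j|\le L$, and $\mathcal K=P\omega(-\partial_z^2)^{-1}$. Define
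\[
\mathsf c(\sigma,X)=\sum_{\ell\ge0}\frac{(-i\sigma^2)^\ell}{(2\ell)!}\,\mathcal C^\ell1,\qquad E=\langle\mathsf c(\sigma_*,\cdot)\rangle .
\]

\begin{lemma}\label{amp}
(i) The forward propagator of (\ref{pg}) between any two times of $[0,\sigma_*]$ has norm at most $n^C$, with respect to the time-dependent norms (\ref{norm}). Also, $\|\mathsf c\|+\|\partial_\sigma\mathsf c\|\le n^Ce^{\sigma/\sqrt2}$.

(ii) The number $E$ is real, and $E\ge e^m/m$.
\end{lemma}

\begin{proof}
(i) The system preserves $l$. For $l=0$, $p$ is constant, and the claim follows from $\|\mathcal B\|\le n^C$. Fix $l\ne0$. In view of the definition of $R$, we have to show that the propagator over a time $\sigma$ is at most $n^Ce^{|l|\sigma/\sqrt2}$ in the norm $\sum e^{m|j|/L}|p_{jk}|$. The weight in $k$ lies between $1$ and $2$ and can be ignored.

We begin with the Hilbert norm $(\sum k^{-2}|p_{jk}|^2)^{1/2}$. By (\ref{omega}), $\mathcal K$ is self-adjoint and $0\le\mathcal K\le1$. So $\mathcal B$ is self-adjoint, with eigenvalues $\beta\in[-1,1]$. On an eigenspace, the matrix $\mathcal M$ of (\ref{pg}) satisfies $\mathcal M^2=\mu^2$, where $\mu^2=-il\beta$, and
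\[
e^{\sigma\mathcal M}=\cosh(\sigma\mu)+\frac{\sinh(\sigma\mu)}\mu\mathcal M,\qquad|\Re\mu|=\sqrt{|l\beta|/2}\le|l|/\sqrt2 .
\]
The propagator is thus at most $Cm^2e^{|l|\sigma/\sqrt2}$. Conjugation by $e^{m|j|/L}$ changes $\mathcal C$ by an operator of norm at most $Cm/L=Cm^{-3}$. Since $\sigma_*\le Cm$, the Gronwall inequality shows that the same bound holds with this weight in the Hilbert norm. That weighted Hilbert norm is dominated by the weighted $\ell^1$ norm. By the Cauchy--Schwarz inequality, $\mathcal B$ maps the former into the latter with norm at most $n^C$. Integrating first the equation for $g$, and then the one for $p$, proves the claim. The bound on $\mathsf c$ is obtained in the same way, with $l=1$ and with $\mathcal K$ replaced by $1$.

(ii) We have $\langle\mathcal C^\ell1\rangle=0$ for odd $\ell$, so $E$ is real. Furthermore, $\mathcal C^\ell1=\cos^\ell X$ for $\ell\le L$, and the terms with $\ell>L$ contribute $o(1)$. By Laplace's method,
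\[
E=\frac1\pi\Re\int_{-\pi/2}^{\pi/2}\cosh\big((1-i)m\sqrt{\cos X}\big)dX+o(1)=\frac{e^m}{(\sqrt2\pi m)^{1/2}}\Big(\cos\big(m-\tfrac\pi8\big)+o(1)\Big).
\]
The cosine equals $1$, by the choice of $m$.
\end{proof}

\subsection{The forces and the reduced equation}

Let $c_*\in(2,3)$ be the first zero of the Bessel function $\mathsf J_0$. The numbers $j_1=\mathsf J_1(c_*)$ and $j_2=\mathsf J_2(c_*)=2j_1/c_*$ do not vanish. The function $\mathsf e(\xi)=e^{-ic_*\cos\xi}$ has mean zero, its Fourier coefficients decay factorially, and
\[
\mathsf e'(\xi)=2ij_1\sin\xi+4j_2\sin2\xi+\text{higher sine modes}.
\]
With $\varphi$ as in Definition \ref{state}, set
\[
\psi=P\big(\omega(2\phi-\varphi)\big),\qquad b(z)=\frac{\Im\psi}{j_1}\sin Kz+\frac{\Re\psi}{2j_2}\sin2Kz .
\]
Then $b$ is real and even, and $\|b\|\le n^C$. The product $b\,\mathsf e'(Kz)$ equals $\psi$ plus a function with frequencies $|k|\ge9K/10$. The choice of $\psi$ cancels, to first order, the error in the profile $\varphi$. Indeed, $\omega(2\phi-\varphi)\varphi=\omega-\omega(\varphi-\phi)^2$ by (\ref{omega}), and $P$ changes $\omega(2\phi-\varphi)$ by at most $n^C/K$ in $\A$. Therefore
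\begin{equation}\label{feed}
\|\psi\varphi-\omega\|_\A\le n^C\ep .
\end{equation}

Let $\chi_1(\tau)\ge0$ be smooth, supported in $[\tau_1/2,\tau_1]$, and of integral one, and put $\chi_0=1-\int_0^\tau\chi_1$. Let $\chi_2$ and $\chi_4$ be smooth cutoffs, supported in $[\tau_1,\tau_2]$ and $[\tau_3,\tau_4]$ respectively, and equal to $1$ there except within $2^{-n}$ of the endpoints. The derivatives of order $k$ of these functions can be taken to be at most $C_k2^{(k+1)n}$. Let $U^\circ(z,t)$ solve $\partial_tU^\circ+f_0U^{\circ\perp}=0$, with $U^\circ|_{t=0}=\bar v_0$. Define
\begin{gather*}
U=\chi_0U^\circ+K^\alpha\Big(\frac{(c_*\chi_1+\chi_4/L)\cos Kz}N,\ \frac{\chi_2\,b(z)}{N_+}\Big),\qquad\Sigma=\frac\kappa E\cos Y\,P\phi_+,\\
F_n=\partial_tU+f_0U^\perp,\qquad Q_n=K^{2\alpha-1}\chi_1\Sigma .
\end{gather*}
These forces are admissible and have the required support. We have $\|F_n\|_{C^k}\le K^{C_k}/N$ and $\|Q_n\|_{C^k}\le N^{C_k}e^{-m}$, which by (\ref{orders}) gives the bound in Proposition \ref{stage}. By Lemma \ref{amp}(ii),
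\begin{equation}\label{seed}
\|\Sigma\|\le n^C\rho\quad\text{for }\tau\le\tau_1 .
\end{equation}

Decompose the solution of (\ref{gal}) as
\[
T=T^\circ+K^{\alpha-1}\Theta,\qquad v=U+\cV T+\bar r+\tilde r,
\]
where $T^\circ=e^{-t\Lambda^\alpha}\bar T_0$, $\bar r$ is independent of $(x,y)$, and $\tilde r$ has zero horizontal mean. We write $A\lesssim B$ for $A\le K^{o(1)}B$.

\begin{lemma}\label{red}
As long as $\tau\le\tau_5$ and $\|\Theta\|\le\ep^{-3}$, we have
\begin{gather}
\|\tilde r\|\le2N^{-2}e^{-N^2t/2}+CK^2N^{-3},\qquad\|\bar r\|\lesssim K^{\alpha-2}/N,\label{rr}\\
\|S\|+\|v\cdot\nh T+w\partial_zT\|\le K^2,\label{quad}
\end{gather}
and
\begin{equation}\label{model}
\partial_\tau\Theta+|D|^\alpha\Theta+(c_*\chi_1+\chi_4/L)\mathcal S\Theta+\Pi\big(\chi_2b\,\partial_Y\Theta+\cW\Theta\,D\Theta\big)=\chi_1\Sigma+O(\ep^{-3}\rho^2).
\end{equation}
\end{lemma}

\begin{proof}
Initially $\|\tilde r\|\le2N^{-2}$ and $\bar r=0$. By continuity, we may assume that $\|\tilde r\|\le4N^{-2}$ and $\|\bar r\|\le(KN)^{-1}$, since (\ref{rr}) improves both bounds. On the range of $\Pi$, we have $\|\nh f\|\lesssim N\|f\|$ and $\|\partial_zf\|\lesssim K\|f\|$. It follows that
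\begin{gather*}
\|U\|\lesssim K^\alpha/N,\qquad\|U^\circ\|+\|\bar r\|+\|\cV T+\tilde r\|+\|\partial_z(\cV T+\tilde r)\|\lesssim K^{\alpha-1}/N,\\
\|w-K^{\alpha-1}\cW\Theta\|\lesssim1/N,\qquad\|w\|+\|\partial_zw\|\le C\ep^{-3}K^{\alpha-1},\qquad\|\partial_zT^\circ\|\le2\rho^2K^\alpha .
\end{gather*}
These bounds give $\|S\|\le K^2/N$ and (\ref{quad}).

Multiply the temperature equation by $K^{1-2\alpha}$. The terms not displayed in (\ref{model}) are the images under $\Pi$ of
\[
K^{-\alpha}(\chi_0U^\circ+\cV T+\bar r+\tilde r)\cdot\nh\Theta,\qquad K^{-\alpha}(w-K^{\alpha-1}\cW\Theta)\partial_z\Theta,\qquad K^{1-2\alpha}w\partial_zT^\circ .
\]
The first two have norm $\lesssim K^{-1}$, and the third is $O(\ep^{-3}\rho^2)$. This proves (\ref{model}), and shows that $\|\partial_\tau\Theta\|\lesssim1$.

Since $\bar w=0$, the momentum equation splits into
\[
\partial_t\tilde r-\Delta_H\tilde r=-\cV\partial_tT-\Pi\mathbb P(S-\bar S),\qquad
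\partial_t\bar r+f_0\bar r^\perp=-\Pi\,\partial_z\overline{w(\cV T+\tilde r)} .
\]
The first right-hand side is $O(K^2/N)$. The modes of $\tilde r$ are damped at a rate at least $N^2$, while the weight grows at a rate at most $\lambda K^\alpha\le N^2/2$. This gives the bound on $\tilde r$. The second right-hand side has norm $\lesssim K^{2\alpha-2}/N$, and $t\lesssim K^{-\alpha}$. This gives the bound on $\bar r$.
\end{proof}

\subsection{Evolution of the temperature}

\begin{proof}[Proof of Proposition \ref{stage}]
We compare $\Theta$ with the sheared wave
\[
H(\tau)=\begin{cases}\ep^{-2}\,\Pi\Re\big(e^{iX}\varphi\,e^{-ic_*(1-\chi_0(\tau))\cos Kz}\big),&0\le\tau\le\tau_1,\\
e^{-(\tau-\tau_1)|D|^\alpha}H(\tau_1),&\tau_1\le\tau\le\tau_3,\\0,&\tau>\tau_3 .\end{cases}
\]
It satisfies $\|H\|\le n^C\ep^{-2}$. Because $\mathsf e$ has mean zero, for $\tau\ge\tau_1$ it contains only frequencies $|k|\ge K/2$. Hence
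\begin{equation}\label{H}
\|\cW H\|\le\ep^{-3}K^{-2}\quad\text{for }\tau\ge\tau_1,\qquad\|H(\tau_3)\|\le\ep^{-3}e^{-n/2}.
\end{equation}
Put $\theta=\Theta-H$. We assume that $\|\theta\|\le\rho^{3/4}$ up to some time, so that Lemma \ref{red} applies, and we show that $\|\theta\|\le\ep^{-C}\rho$ up to that time. By continuity, and because the jump of $H$ at $\tau_3$ is small, both bounds then hold on $[0,\tau_5]$.

Call a function \emph{negligible} if it is $O(\ep^{-C}\rho^{3/2})$. The letter $f$ will stand for any source with $\int\|f\|d\tau\le\ep^{-C}\rho^{3/2}$. By (\ref{orders}), the following are such sources: the error in (\ref{model}), the term $\Pi(\cW\theta\,D\theta)$, any term which is $O(\ep^{-C}/K)$, and any term which is $O(\ep^{-C})$ and acts only for a time $C2^{-n}$.

\textbf{Step 1. Shearing, $0\le\tau\le\tau_1$.} The initial value $\theta(0)=K^{1-\alpha}T^\sharp$ is negligible. Without truncation, $H$ would solve $\partial_\tau H+c_*\chi_1\cos(Kz)\partial_XH=0$ exactly. The part removed by $\Pi$ is $O(e^{-1/\ep})$, by the factorial decay of the Bessel coefficients. As this step lasts only $2^{-n}$,
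\[
\partial_\tau\theta+c_*\chi_1\mathcal S\theta=\chi_1\Sigma+f .
\]
Since $\mathcal S\Sigma=0$, Lemma \ref{shear} shows that $\theta-(1-\chi_0)\Sigma$ is negligible. In particular, $\|\theta\|\le n^C\rho$ by (\ref{seed}).

\textbf{Step 2. Amplification, $\tau_1\le\tau\le\tau_2$.} Set
\[
p=\ep^{-1}P\theta,\qquad g=P(b\theta),\qquad G=\ep^2DH,\qquad\mathcal N=\sup(\|\theta\|+\|p\|),
\]
where the supremum is over the part of this step under consideration. We have $\partial_YH=0$ and $\|\cW(1-P)\theta\|\le CK^{-2}\|\theta\|$. So (\ref{model}) and (\ref{H}) give
\begin{equation}\label{theta}
\partial_\sigma\theta+\ep|D|^\alpha\theta+\ep\Pi(b\,\partial_Y\theta)+\Pi(G\,\cW p)=f .
\end{equation}
The frequency localization of $G$ implies $P(G\,\cW p)=0$. Hence
\begin{equation}\label{peq}
\partial_\sigma p=-\partial_Yg+O(\ep\mathcal N)+f .
\end{equation}

To find the equation for $g$, note that $\varphi$ has frequencies $|k|\le\ep K$ and that $\tau-\tau_1\le Cm\ep$. Therefore
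\[
G=\Re\big(e^{iX}\varphi\,\mathsf e'(Kz)\big)+O(n^C\ep).
\]
The map $\theta\mapsto P(b\theta)$ sees only the frequencies $|k|\le3K$. It is thus unaffected by the vertical truncation in $\Pi$, and $\|P(b|D|^\alpha\theta)\|\le n^C\|\theta\|$. The function $\varphi\,\cW p$ has frequencies $|k|\le K/5$, so that only the part $\psi$ of $b\,\mathsf e'(Kz)$ survives the projection $P$. By (\ref{feed}),
\[
P\big(b\,\Pi(G\,\cW p)\big)=P\Pi\big(\Re(e^{iX}\psi\varphi)\,\cW p\big)+O(n^C\ep\mathcal N)=-\mathcal Bp+O(n^C\ep\mathcal N).
\]
Consequently,
\begin{equation}\label{geq}
\partial_\sigma g=\mathcal Bp+O(n^C\ep\mathcal N)+f .
\end{equation}

At $\sigma=0$, both $p-\Sigma/\ep$ and $g$ are negligible, since $P(b\Sigma)=0$. By Lemma \ref{amp}(i), we get $\|p\|\le n^C(\rho/\ep+\ep\mathcal N)$. The weight does not increase during this step, so (\ref{theta}) gives the same bound for $\|\theta\|$. Thus $\mathcal N\le n^C\rho/\ep$.

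Now let
\[
p_*=\frac\kappa{\ep E}\Re\big(e^{iY}\mathsf c\big)P\phi_+,\qquad g_*=\frac\kappa{\ep E}\Re\big(ie^{iY}\partial_\sigma\mathsf c\big)P\phi_+ .
\]
This pair starts from $(\Sigma/\ep,0)$. We have $\partial_\sigma^2\mathsf c=-i\mathcal C\mathsf c$, and $\|\mathcal KP\phi_+-P\phi_+\|_\A\le n^C/K$ because $\omega W_*=\phi_+$. By Lemma \ref{amp}, $(p_*,g_*)$ therefore solves (\ref{pg}) up to a source $f$. Subtracting it from (\ref{peq})--(\ref{geq}) and applying Lemma \ref{amp}(i) again, we find $\|p-p_*\|\le n^C\rho$. By the definition of $E$,
\begin{equation}\label{out}
P\langle\theta\rangle(\tau_2)=\kappa\cos Y\,P\phi_++O(n^C\ep\rho).
\end{equation}

\textbf{Step 3. Relaxation, $\tau_2\le\tau\le\tau_3$.} Here
\[
\partial_\tau\theta+|D|^\alpha\theta=-\Pi(DH\,\cW P\theta)+f .
\]
The first term on the right is annihilated by $P$. So $P\theta-e^{-(\tau-\tau_2)|D|^\alpha}P\theta(\tau_2)$ is negligible. Inserting this into the equation gives $\|\theta\|\le\ep^{-C}\rho$. By (\ref{H}), the jump of $\theta$ at $\tau_3$ is negligible.

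\textbf{Step 4. Erasure, $\tau_3<\tau\le\tau_5$.} Now $\theta=\Theta$, and
\[
\partial_\tau\Theta+(|D|^\alpha+\mathcal S/L)\Theta=f .
\]
On the modes with $j\ne0$, the decay in Lemma \ref{shear} compensates for the growth of $\Gamma$. On the modes with $j=0$, the operator $\mathcal S$ vanishes. Thus $\|\Theta\|\le\ep^{-C}\rho$, which closes the continuity argument.

Up to a negligible error, $\langle\Theta\rangle$ evolves by $e^{-\tau|D|^\alpha}$ during this step. By the time $\tau_4$ this makes $(1-P)\langle\Theta\rangle$ negligible. Over Steps 3 and 4, the diffusion changes $P\phi_+$ by at most $n^CK^{-\alpha}$ in $\A$. So (\ref{out}) yields
\begin{equation}\label{final}
\langle\Theta\rangle(\tau_4)=\kappa\cos Y\,P\phi_++O(n^C\ep\rho),\qquad\text{where }R=\rho/\kappa,\quad\Gamma=e^m .
\end{equation}

\textbf{Conclusion.} Property (i) follows from $\|\Theta\|\le\ep^{-3}$ and the bounds on $U$, $\bar r$ and $\tilde r$. Property (ii) follows from (\ref{quad}) and (\ref{alg}). The first part of (iii) holds because $\Gamma(\tau_4)=e^m$.

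It remains to check Definition \ref{state} at the level $n+1$. The frequencies of $\langle(v,T)\rangle$ satisfy $|l|\le m_+$ and $|k|\le K/\ep\le\ep_+K_+$. Recall that $K^{\alpha-1}\kappa=a_+$. The modes $|l|=1$ and $|l|\ge2$ of (\ref{final}), together with (\ref{kappa}), give
\[
\|\varphi_+-\phi_+\|_\A\le n^C\ep\le\ep_+^{1/2},\qquad\|T_+^\sharp\|_\A\le K^{\alpha-1}\rho R^{-2}=a_+\kappa/\rho\le\rho_+^2a_+ .
\]
For the mean temperature, since $\alpha>0$,
\[
\|\partial_z\bar T\|_\A\le\rho^2K^\alpha+\ep^{-1}\rho K^\alpha\le K^\alpha\le\rho_+^2K_+^\alpha .
\]
Finally, $U=0$ at $\tau_4$. Thus $\bar v=\bar r$ and $\langle v\rangle-\bar v-\cV\langle T\rangle=\langle\tilde r\rangle$. By (\ref{rr}) and (\ref{orders}), these have norms at most $(K_+N_+)^{-1}$ and $N_+^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{The cascade.} Take $n_0$ large. For $n=n_0$, let $\varphi$ be the part of $\phi$ with $|k|\le\ep K$, and set $T_0=a\cos(Nx)\varphi$ and $v_0=\cV T_0$. This is an $n_0$-state. The equations are invariant under horizontal rotation by a right angle, so Proposition \ref{stage} can be applied repeatedly. Put
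\[
t_{n_0}=0,\qquad t_{n+1}=t_n+d_n,\qquad t_*=\lim_{n\to\infty}t_n .
\]
Let $\mathcal U_n=(v_n,T_n)$ and $(F_n,Q_n)$ be the solution and the forces of stage $n$, translated so as to start at $t_n$. For large $n_0$ we have $t_*<\delta$. By property (i), we also have $\|v_n\|_\A+\|\nabla v_n\|_\A+\|T_n\|_\A\le\min\{\delta,1\}$ for all $n$.

\textbf{Gluing.} On $I_n=[t_{n+1},t_{n+1}+N_n^{-4}]$, the forces of the stages $n$ and $n+1$ vanish. By property (ii), both $\mathcal U_n$ and $\mathcal U_{n+1}$ solve the unforced system (\ref{M1})--(\ref{M2}) there, up to errors of size $e^{-m_n/2}$ in $\A$. Their frequencies are at most $N_n^{3/2}$. Hence their difference $Z$ satisfies
\[
\|\partial_tZ\|_\A\le CN_n^3\|Z\|_\A+2e^{-m_n/2},\qquad\|Z(t_{n+1})\|_\A\le e^{-m_n},
\]
and so $\|Z\|_\A\le Ce^{-m_n/2}$ on $I_n$.

Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ near $1$, and put $\chi^n(t)=\chi(N_n^4(t-t_{n+1}))$. Define $(v,T)=\chi^n\mathcal U_n+(1-\chi^n)\mathcal U_{n+1}$ on $I_n$, and $(v,T)=\mathcal U_n$ on the remaining part of $[t_n,t_{n+1}]$. This pair is smooth on $\overline\Omega\times[0,t_*)$ and has the stated uniform bound. It solves (\ref{M1})--(\ref{M2}) with
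\[
F:=\partial_tv-\Delta_Hv+\mathbb PS-\nh\Phi,\qquad Q:=\partial_tT+v\cdot\nh T+w\partial_zT+\Lambda^\alpha T .
\]

\textbf{Smoothness of the forces.} By property (ii) and the bound on $Z$, the error $(F-F_n,Q-Q_n)$ has supremum at most $e^{-m_n/3}$ on $\overline\Omega\times[t_n,t_{n+1}]$. Differentiating (\ref{gal}) repeatedly shows that its space-time $C^j$ norm is at most $N_n^{C_j}$, for every $j$. The interval has length at least $1/N_n$. By interpolation, for every $j$,
\[
\|(F,Q)\|_{C^j(\overline\Omega\times[t_n,t_{n+1}])}\le C_jN_n^{-1/2}+N_n^{C_j}e^{-m_n/6}.
\]
By (\ref{orders}), this tends to zero as $n\to\infty$. So the extension of $(F,Q)$ by zero to $t\ge t_*$ is smooth, and it is admissible. Its $C^k$ norm is at most $\delta$ if $n_0$ is large.

\textbf{Blowup.} At the time $t_n$, the horizontal Fourier mode of $T$ which carries the $n$-state has frequency $N_n$ and $L^2$ norm at least $ca_n$. Since $a_n=N_n^{-o(1)}$,
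\[
\|T(t_n)\|_{H^\sigma}\ge ca_nN_n^\sigma\to\infty\qquad\text{for every }\sigma>0 .
\]
Finally, identity (\ref{diff}) holds for all $\alpha\in(0,2)$. When $(v_2,T_2)$ is smooth, its right-hand side is at most $C\|(v,T)\|_2(\|(v,T)\|_2+\|\nh v\|_2)$. A global strong solution with our data and forces would therefore coincide with the constructed one on $[0,t_*)$. This contradicts $T\in L^\infty(0,t_*;H^1)$.
\end{proof}

\begin{remark}\label{rem6}
The same construction gives blowup when $-\nu\partial_z^2v$, $\nu>0$, is added to the left-hand side of (\ref{1.1}). One includes this operator in the equation for $U^\circ$ and in the definition of $F_n$. In Lemma \ref{red}, the equations for $\bar r$ and $\tilde r$ gain a dissipative term, and the latter gains the source $\nu\partial_z^2\cV T=O(K^2/N)$. The estimates are unchanged.
\end{remark}

\end{document}
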